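\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fe}{\mathfrak e}

\title[Vanishing corner regularization]{Regularized curvature flow with a nonconvex anisotropy: convergence to the evolution with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

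\begin{document}

\begin{abstract}
Given a smooth nonconvex planar anisotropy, we consider the fourth order regularization of the anisotropic curvature flow due to Di Carlo, Gurtin and Podio-Guidugli. Assuming that the initial curves converge together with their energies, we prove that its solutions converge, as the regularization vanishes, to the evolution with corners of Angenent and Gurtin, as long as the latter is classical. The rate is algebraic, any smooth positive kinetic coefficient and any constant driving force are allowed, and the approximating curves may contain wrinkles and loops. For convex curves without driving force the convergence holds at all times before extinction.
\end{abstract}

\maketitle

\section{Introduction}

The interfacial energy of a crystal is often a nonconvex function of the orientation. Its Wulff shape then has corners, and whole intervals of orientations are missing from the equilibrium interface (see e.g. \cite{Gurtin,Herring}). In the plane, the associated law of motion is
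\begin{equation}\label{eq:AG}
b(\theta)V=g(\theta)\kappa-U,\qquad g:=f+f''.
\end{equation}
Here $\theta,$ $\kappa$ and $V$ are the tangent angle, the curvature and the normal velocity, $f>0$ is the energy density, $b>0$ is the kinetic coefficient and $U\in\R$ is a driving force. For a nonconvex energy $g$ changes sign, so that \eqref{eq:AG} is forward-backward parabolic.

There are two classical remedies. Angenent and Gurtin \cite{AG89,AG94} solve \eqref{eq:AG} among piecewise smooth curves whose corners jump across the missing orientations; a related level set theory is developed in \cite{GSS}. Di Carlo, Gurtin and Podio-Guidugli \cite{DGP}, following an idea going back to Herring \cite{Herring}, replace the anisotropic length with
$$
\cF_\eps(\gamma):=\int_\gamma\Big(f(\theta)+\frac{\eps^2}{2}\kappa^2\Big)ds,
$$
which leads to the parabolic equation
\begin{equation}\label{eq:DGP}
b(\theta)V=g(\theta)\kappa-\eps^2\Big(\kappa_{ss}+\frac12\kappa^3\Big)-U.
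\end{equation}
Regularizations of this kind are the usual way of computing strongly anisotropic evolutions (see e.g. \cite{CO,GLNZ,Voigt}). The subject of this paper is whether the two remedies agree as $\eps\to0.$ To our knowledge this question has remained open since the introduction of \eqref{eq:DGP}, even for short times and convex curves.

Let us recall what is known. In the static case, Spencer \cite{Spencer} recovered the corners of the Wulff shape by matched asymptotics, and Braides and Malchiodi \cite{BM} computed corner energies by $\Gamma$-convergence. In the isotropic case, where no corners occur, higher order regularizations converge to the mean curvature flow before its first singularity \cite{BMN}; see \cite{BLNS} for curves with fixed endpoints. The closest result is due to Bellettini, Bertini, Mariani and Novaga \cite{BBMN}. It concerns the one-dimensional Cahn--Hilliard equation, a long-wave approximation of \eqref{eq:DGP} \cite{Voigt}, and gives convergence to a Stefan problem for all times, provided the initial energies converge. Numerical experiments indicate that such an assumption is needed \cite{BFG}. The proof in \cite{BBMN} uses that the limit is the gradient flow of a convex functional in a fixed Hilbert space. This structure is absent in \eqref{eq:DGP}, whose solutions, moreover, obey no comparison principle and need not be graphs over the limit curve.

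Our main result (Theorem \ref{teo:main}) answers the question for classical solutions. If $\{\Gamma(t)\}_{t\in[0,T]}$ is an evolution with corners in the sense of Definition \ref{def:flow}, then every solution $\gamma$ of \eqref{eq:DGP} satisfies
$$
\sup_{t\in[0,T]}d(\gamma(t),\Gamma(t))\le C\Big(\eps+d(\gamma(0),\Gamma(0))+|\cF_\eps(\gamma(0))-\cF_0(\Gamma(0))|\Big)^\beta
$$
as soon as the right-hand side is small. Here $d$ is the Fr\'echet distance, and $C,\beta>0$ do not depend on $\eps$ or $\gamma.$ Energies and velocities converge as well. Nothing is assumed on the profile of $\gamma(0)$ near the corners, nor on its embeddedness or its index. For convex curves and $U=0$ we obtain convergence on the whole lifespan of the limit (Corollary \ref{cor:convex}). For general curves we do not go past the first singular time, at which, for instance, an arc may disappear.

The proof starts from the relative energy method of Fischer, Hensel, Laux and Simon \cite{FHLS}, adapted to smooth convex anisotropies by Laux, Stinson and Ullrich \cite{LSU}. At a corner this method does not close. Indeed, displacing the corner by a distance $\ell$ costs a relative energy of order $\ell^2,$ but produces an error of order $\ell$ in its time derivative, since the weighted curvature $g\kappa$ jumps there. We split this error by means of a shifted corner, defined through averaged heights of $\gamma$ over the two adjacent arcs. Shifts are a known device in relative entropy estimates, see \cite{FHMM,Leger}. One part of the error comes from wrinkles, and for a suitable choice of the shift it is bounded by a fraction strictly less than one of the dissipation. The other part is essentially the rate at which the displacement of the corner sweeps area, and we write it as the derivative of a small corrector, up to harmless terms.

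The plan of the paper is the following. Section \ref{sec:notation} contains the definitions, and Section \ref{sec:regularized} the basic properties of \eqref{eq:DGP}. The relative energy is introduced in Section \ref{sec:relative}, and the corners are analysed in Section \ref{sec:corner}. Convergence is proved in Section \ref{sec:convergence} and applied to convex curves in Section \ref{sec:convex}. Section \ref{sec:final} lists some questions that we leave open.

\section{Notation and main definitions}\label{sec:notation}

\subsection{Anisotropy}
We fix $U\in\R$ and positive functions $f,b\in C^\infty(\R/2\pi\Z).$ Let $\tau(\theta):=(\cos\theta,\sin\theta),$ $\nu(\theta):=(-\sin\theta,\cos\theta)$ and
$$
P:=f\tau+f'\nu,\qquad K:=\{p\in\R^2:\ p\cdot\tau(\theta)\le f(\theta)\text{ for all }\theta\}.
$$
Up to a rotation by $90^o,$ these are the Cahn--Hoffman vector and the Wulff shape. Note that $P'=g\nu.$ An angle $\theta$ is \emph{stable} if $P(\theta)\in K.$ Throughout the paper we make the following nondegeneracy assumption:
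\begin{itemize}
\item[(A)] the set $\Sigma$ of stable angles is a proper subset of $\R/2\pi\Z,$ it consists of finitely many disjoint closed intervals of positive length, and $g>0$ on $\Sigma.$
\end{itemize}
The model example is $f=1+\mu\cos k\theta$ with $k\ge2$ and $(k^2-1)^{-1}<\mu<1.$ The components of the complement of $\Sigma$ are the \emph{missing intervals}. By elementary convexity, $P$ maps $\Sigma$ onto $\partial K,$ and the missing intervals correspond to the normal cones at the corners of $K.$ In particular they are shorter than $\pi,$ and $P$ has the same value at their two endpoints. Moreover,
\begin{equation}\label{eq:support}
f(\theta)-P(\theta^*)\cdot\tau(\theta)\ge0\qquad\text{for all }\theta\text{ and all }\theta^*\in\Sigma,
\end{equation}
with equality only if $\theta=\theta^*$ or if $\theta,\theta^*$ are the endpoints of a missing interval.

\subsection{Curves}
All curves are closed and oriented. Along an immersed curve $\gamma$ we denote by $s$ the arclength, by $\tau=\tau(\theta)$ and $\nu=\nu(\theta)$ the tangent and the normal, and by $\kappa=\theta_s$ the curvature. Subsets of $\gamma$ are understood as sets of parameters, and $|A|$ is the length of such a set $A.$ The Fr\'echet distance $d(\gamma_1,\gamma_2)$ is the infimum of $\|\gamma_1-\gamma_2\circ\varphi\|_\infty$ over the orientation preserving homeomorphisms $\varphi$ between the parameter circles.

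\subsection{Admissible curves and flows}
Let $N\ge1,$ and let $X:\R/N\Z\to\R^2$ be continuous and injective, and a smooth immersion on each $[j,j+1].$ Denote its tangent angle by $\theta^*$ and its curvature by $\kappa^*.$ We call the curve \emph{admissible} if
\begin{itemize}
\item $\theta^*(a)$ lies in the interior of $\Sigma$ for $a\notin\Z;$
\item at each vertex $j\in\Z,$ the limits $\theta_j^\pm:=\theta^*(j\pm)$ are the two endpoints of a missing interval, and $\kappa^*(j\pm)\ne0.$
\end{itemize}
We take $\theta^*$ right-continuous and write
$$
\tau_j^\pm:=\tau(\theta_j^\pm),\qquad \nu_j^\pm:=\nu(\theta_j^\pm),\qquad b_j^\pm:=b(\theta_j^\pm),\qquad H_j^\pm:=g(\theta_j^\pm)\kappa^*(j\pm).
$$
The vertex is \emph{convex} if its missing interval is $(\theta_j^-,\theta_j^+),$ and \emph{concave} otherwise. Since $\theta^*$ takes values in $\Sigma,$ both $H_j^\pm$ are positive at a convex vertex and both are negative at a concave one. Observe that $P(\theta^*)$ is continuous across the vertices.

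\begin{definition}[Evolution with corners]\label{def:flow}
A family $\{\Gamma(t)\}_{t\in[0,T]}$ of admissible curves $X(\cdot,t)$ is an \emph{admissible flow} if $X$ is smooth on each $[j,j+1]\times[0,T]$ and satisfies there
$$
b(\theta^*)\,X_t\cdot\nu(\theta^*)=g(\theta^*)\kappa^*-U.
$$
\end{definition}

We refer to \cite{AG94} for the initial value problem, and to Section \ref{sec:convex} for the convex case. On each arc $\theta^*$ solves a parabolic equation with constant boundary values. Hence, by the strong maximum principle and Hopf's lemma, admissibility persists as long as the solution is piecewise smooth and embedded.

\section{The regularized flow}\label{sec:regularized}

For a smooth immersed curve $\gamma$ set
\begin{equation}\label{eq:S}
S:=g(\theta)\kappa-\eps^2\Big(\kappa_{ss}+\frac12\kappa^3\Big),
\end{equation}
and define the \emph{stress}
\begin{equation}\label{eq:sigma}
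\sigma:=P(\theta)-\frac{\eps^2}{2}\kappa^2\tau-\eps^2\kappa_s\nu
=P(\theta)-\frac{3\eps^2}{2}\kappa^2\tau-\eps^2(\kappa\nu)_s.
\end{equation}
Differentiating, we find
\begin{equation}\label{eq:balance}
\sigma_s=S\nu.
\end{equation}
An \emph{$\eps$-flow} is a smooth family of immersions with $\gamma_t=V\nu$ and $b(\theta)V=S-U.$ From $\theta_t=V_s,$ $\kappa_t=V_{ss}+\kappa^2V$ and $(ds)_t=-\kappa V\,ds$ we get
\begin{equation}\label{eq:firstvar}
\frac{d}{dt}\cF_\eps(\gamma)=-\int_\gamma SV\,ds.
\end{equation}

\begin{proposition}[Global existence]\label{prop:global}
For every $\eps>0$ and every smooth immersed curve $\gamma_0$ there is a unique $\eps$-flow starting from $\gamma_0,$ and it is defined for all $t\ge0.$
\end{proposition}

\begin{proof}
The argument of Dziuk, Kuwert and Sch\"atzle \cite{DKS} applies. For normal graphs the equation is quasilinear parabolic, which gives uniqueness and local existence. By \eqref{eq:firstvar}, $\frac d{dt}\cF_\eps=-\int(bV^2+UV)\,ds\le C\cF_\eps.$ Hence the length $L$ and $\|\kappa\|_{L^2}$ are bounded on bounded time intervals, and so is $1/L,$ because $L\|\kappa\|_{L^2}^2\ge4\pi^2.$

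Let $m\ge1.$ Two integrations by parts and Young's inequality bound $\frac d{dt}\int(\partial_s^m\kappa)^2ds$ by $-c\eps^2\int(\partial_s^{m+2}\kappa)^2ds$ plus finitely many terms $C_\eps\int\prod_{i=1}^q|\partial_s^{k_i}\kappa|\,ds.$ In these terms $q\ge2,$ $k_i\le m+1$ and $\sum k_i+q\le2m+6,$ with $q\ge3$ in case of equality. Thus $\sum k_i+q/2<2m+5.$ Under this condition, \cite[Proposition 2.5]{DKS} bounds each term by an arbitrarily small multiple of $\int(\partial_s^{m+2}\kappa)^2ds$ plus a constant depending on the bounds for $\|\kappa\|_{L^2}$ and $1/L.$ Therefore all derivatives of $\kappa$ are bounded on bounded time intervals, and the flow extends as in \cite[Section 3]{DKS}.
\end{proof}

\section{Relative energy}\label{sec:relative}

In Sections \ref{sec:relative}--\ref{sec:convergence} we fix an admissible flow $\{\Gamma(t)\}_{t\in[0,T]}.$ The constants $c,C>0,$ and those implicit in $O(\cdot),$ depend only on $f,b,U$ and this flow.

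\subsection{Tubular coordinates}
At each vertex let
\begin{equation}\label{eq:lambda}
\lambda_j^\pm(t):=b_j^\pm|H_j^\pm(t)|.
\end{equation}
The reason for this choice will appear in Lemma \ref{lem:shift}. Define $u_j(t),v_j(t)\in\R^2$ by $u_j\pm v_j=\lambda_j^\pm\tau_j^\pm$ at a convex vertex, and by $u_j\mp v_j=\lambda_j^\pm\tau_j^\pm$ at a concave one. Then $\det(u_j,v_j)>0.$ After reparametrizing the arcs we may assume that, for some $a_0\in(0,1/2),$
\begin{equation}\label{eq:graph}
X(a,t)=X(j,t)+(a-j)u_j(t)+h_j(a,t)v_j(t),\qquad |a-j|\le a_0.
\end{equation}
Here $h_j$ is smooth on either side of $j,$ and $h_j=|a-j|+O(|a-j|^2)$ at a convex vertex, with the opposite sign at a concave one.

Choose a smooth field $v(a,t)$ with $\det(X_a,v)>0$ and, decreasing $a_0$ if needed, $v=v_j$ for $|a-j|\le a_0.$ For small $w_0\in(0,1/2)$ the map
$$
\Psi(a,w,t):=X(a,t)+w\,v(a,t),\qquad |w|<w_0,
$$
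is, at each time, a bi-Lipschitz homeomorphism onto a neighbourhood $\cU(t)$ of $\Gamma(t).$ We regard $a$ and $w$ as functions of $(x,t).$ Near the $j$-th vertex, $a$ and $n:=w+h_j(a,t)$ are affine functions of $x.$ In particular $a$ is smooth on all of $\cU(t).$

On $\cU(t)$ we define
$$
B:=\Psi_t(a,w,t),\qquad \xi:=(1-w^2)P(\theta^*(a,t)),\qquad H:=\partial_1\xi_2-\partial_2\xi_1.
$$
The operator $D_t:=\partial_t+B\cdot\nabla$ annihilates $a$ and $w.$ The one-sided slopes of $h_j$ at $j$ do not depend on time, so $\partial_th_j$ is $C^{1,1}$ in $a.$ Since
$$
B=X_t(j,t)+(a-j)u_j'+n\,v_j'+(\partial_th_j)v_j\qquad\text{for }|a-j|\le a_0,
$$
the field $B$ is $C^{1,1}$ in $x,$ uniformly in $t.$ The field $\xi$ is Lipschitz, and smooth on either side of $\{a\in\Z\}.$ On each closed arc of $\Gamma(t)$ we have
\begin{equation}\label{eq:onGamma}
H=g(\theta^*)\kappa^*=b(\theta^*)B\cdot\nu(\theta^*)+U,\qquad \theta_t^*=\nu(\theta^*)\cdot\nabla B\,\tau(\theta^*).
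\end{equation}

A reflection of the plane replaces $f(\theta),b(\theta),U$ with $f(-\theta),b(-\theta),-U$ and exchanges convex and concave vertices. We therefore carry out all local computations at a convex vertex.

\subsection{Coercivity}
We say that an immersed curve $\gamma$ \emph{follows} $\Gamma(t)$ if it lies in $\cU(t)$ and $a\circ\gamma$ has degree one. Its \emph{relative energy} is
$$
\cE:=\int_\gamma\fe\,ds,\qquad \fe:=f(\theta)-\xi\cdot\tau+\frac{\eps^2}{2}\kappa^2.
$$
Fix $\eta>0$ so small that the following hold. The lengths of the missing intervals lie in $(10\eta,\pi-10\eta);$ $g\ge c$ within distance $2\eta$ of $\Sigma;$ $\det(\tau(\theta),v)\ge c$ whenever $|\theta-\theta^*|\le2\eta;$ and
\begin{equation}\label{eq:transversal}
|\theta_1-\theta_j^+|+|\theta_2-\theta_j^-|\le C|P(\theta_1)-P(\theta_2)|\qquad\text{if }|\theta_1-\theta_j^+|,\,|\theta_2-\theta_j^-|\le2\eta.
\end{equation}
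The last condition can be met because $P(\theta_j^+)=P(\theta_j^-),$ while $P'(\theta_j^+)$ and $P'(\theta_j^-)$ are linearly independent. Next decrease $a_0$ so that $c|a-j|\le|\theta^*-\theta_j^\pm|<\eta$ for $0<\pm(a-j)\le a_0.$ We split $\gamma$ into the sets
\begin{gather*}
G:=\{|\theta-\theta^*(a,t)|<\eta\},\\
M_j:=\{0\le a-j<a_0,\ |\theta-\theta_j^-|<\eta\}\cup\{-a_0<a-j<0,\ |\theta-\theta_j^+|<\eta\},
\end{gather*}
and the remainder $Y.$ Thus $M:=\bigcup_jM_j$ is the set where $\gamma$ has the orientation of the wrong side of a vertex. By the choice of $\eta$ we have $a_s\ge c$ on $G\cup M.$

\begin{lemma}[Coercivity]\label{lem:coercive}
We have $\fe\ge cw^2+\frac{\eps^2}{2}\kappa^2,$ and
$$
\fe\ge c|\theta-\theta^*|^2\ \text{ on }G,\qquad
\fe\ge c\Big(\min_\pm|\theta-\theta_j^\pm|^2+|a-j|\Big)\ \text{ on }M_j,\qquad
\fe\ge c\ \text{ on }Y.
$$
\end{lemma}

\begin{proof}
Write $\fe=(1-w^2)\Phi+w^2f+\frac{\eps^2}2\kappa^2,$ where
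$$
\Phi:=f(\theta)-P(\theta^*)\cdot\tau(\theta)=\int_{\theta^*}^\theta g(\varphi)\sin(\theta-\varphi)\,d\varphi.
$$
The first assertion follows from \eqref{eq:support}, the one on $G$ from the integral formula, and the one on $Y$ from the equality case in \eqref{eq:support} and compactness. On $M_j\cap\{a\ge j\}$ we use $P(\theta_j^+)=P(\theta_j^-)$ to get
$$
\Phi=\int_{\theta_j^-}^\theta g(\varphi)\sin(\theta-\varphi)\,d\varphi+\int_{\theta_j^+}^{\theta^*}g(\varphi)\sin(\varphi-\theta)\,d\varphi
\ge c|\theta-\theta_j^-|^2+c(\theta^*-\theta_j^+).
$$
The case $a<j$ is symmetric.
\end{proof}

\begin{lemma}[A priori estimates]\label{lem:apriori}
Let $\gamma$ follow $\Gamma(t),$ with $\cE\le\delta\le1.$ Then:
\begin{itemize}
\item[(a)] $|Y|\le C\delta,$ the length of $\gamma$ lies in $[c,C],$ and a lifting of $a$ satisfies
$$
a(s')-a(s)\ge c(s'-s)-C\delta\qquad\text{for }s\le s'.
$$
In particular, for every interval $I$ the set $\{a\in I\}$ lies in an arc of length at most $C(|I|+\delta);$
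\item[(b)] $|M_j\cap\{|a-j|\ge R\}|\le C\delta/R$ for all $R>0,$ and $|M|\le C\sqrt\delta;$
\item[(c)] $|w_s|\le C(\sqrt{\fe}+1_M)$ a.e., and $\|w\|_{L^\infty(\gamma)}+d(\gamma,\Gamma(t))\le C\sqrt\delta.$
\end{itemize}
\end{lemma}

\begin{proof}
The first bounds in (a) and (b) follow from Lemma \ref{lem:coercive}. The rest of (a) holds because $|a_s|\le C,$ $a_s\ge c$ outside $Y$ and $\int_\gamma a_s\,ds=N.$ Taking $R=\sqrt\delta$ then completes (b).

On $G$ we have $|\nabla w\cdot\tau|\le C(|w|+|\theta-\theta^*|),$ and elsewhere $w_s$ is bounded. This gives the estimate for $w_s,$ whence $\int|w_s|\,ds\le C\sqrt\delta.$ As $\int w^2ds\le C\delta,$ we get $|w|\le C\sqrt\delta.$ Finally, $a\circ\gamma$ is within distance $C\delta$ of a homeomorphism with derivative proportional to $\max\{a_s,c\},$ which gives the bound for $d.$
\end{proof}

\subsection{Evolution of the relative energy}
For an $\eps$-flow following $\Gamma$ we set
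$$
W:=V-B\cdot\nu,\qquad \cD:=\int_\gamma b(\theta)W^2ds,\qquad
\cT_j:=(H_j^+-H_j^-)\int_{M_j}\operatorname{sgn}(a-j)\,W\,ds.
$$
Note that
\begin{equation}\label{eq:SW}
S=b(\theta)W+b(\theta)B\cdot\nu+U.
\end{equation}

\begin{proposition}[Relative energy inequality]\label{prop:relative}
Let $\gamma$ be an $\eps$-flow which follows $\Gamma$ on a time interval, with $\cE\le1.$ Then $\cE$ is locally Lipschitz and, for a.e. $t,$
$$
\cE'\le-\cD+\sum_j\cT_j+C\big(\sqrt{\cE\cD}+\cE+\eps^2\big).
$$
\end{proposition}

\begin{proof}
We compute as if $\xi$ were smooth. This is justified by mollification: almost every point of $\gamma$ with $a\in\Z$ belongs to $Y,$ where we only use that the derivatives of $\xi$ are bounded. We have
$$
\frac d{dt}\int\xi\cdot\tau\,ds=\int(\xi_t\cdot\tau-HV)\,ds,\qquad
(\xi\cdot B)_s=HB\cdot\nu+(B\cdot\nabla\xi)\cdot\tau+\xi\cdot\nabla B\,\tau.
$$
Moreover, $\int SB\cdot\nu\,ds=-\int\sigma\cdot\nabla B\,\tau\,ds$ by \eqref{eq:balance}. Combining these identities with \eqref{eq:firstvar}, we obtain
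\begin{equation}\label{eq:identity}
\cE'=-\int(S-H)W\,ds+\int\big[(\sigma-\xi)\cdot\nabla B\,\tau-D_t\xi\cdot\tau\big]ds.
\end{equation}

By \eqref{eq:SW}, the first term equals $-\cD+\int(H-bB\cdot\nu-U)W\,ds.$ By \eqref{eq:onGamma} and Lemma \ref{lem:coercive}, the factor in front of $W$ is $O(\sqrt{\fe})$ on $G\cup Y,$ and it is $(H_j^+-H_j^-)\operatorname{sgn}(a-j)+O(\sqrt{\fe})$ on $M_j.$ So the first term is $-\cD+\sum_j\cT_j+O(\sqrt{\cE\cD}).$

In the second term we may replace $\sigma$ with $P(\theta).$ Indeed, by \eqref{eq:sigma} and an integration by parts, the error is at most $C\eps^2\int(\kappa^2+|\kappa|)\,ds\le C(\cE+\eps^2).$ It remains to show that
\begin{equation}\label{eq:quadratic}
(P(\theta)-\xi)\cdot\nabla B\,\tau-(1-w^2)g(\theta^*)\theta_t^*\sin(\theta-\theta^*)=O(\fe).
\end{equation}
This is clear on $Y.$ On $G$ we have $P(\theta)-\xi=g(\theta^*)(\theta-\theta^*)\nu(\theta^*)+O(\fe).$ Hence, by \eqref{eq:onGamma}, both terms in \eqref{eq:quadratic} equal $g(\theta^*)\theta_t^*(\theta-\theta^*)+O(\fe).$

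On $M_j\cap\{a\ge j\}$ we use that the angles $\theta_j^\pm$ are constant in time. First, this gives $\theta_t^*=O(a-j)=O(\fe).$ Second, by \eqref{eq:onGamma}, $\nu_j^-\cdot\nabla B\,\tau_j^-$ vanishes at the vertex, so that $\nu_j^-\cdot\nabla B\,\tau=O(\sqrt{\fe}).$ Since $P(\theta)-\xi=g(\theta_j^-)(\theta-\theta_j^-)\nu_j^-+O(\fe),$ we get \eqref{eq:quadratic}. The case $a<j$ is symmetric.
\end{proof}

\section{Analysis near a corner}\label{sec:corner}

Lemma \ref{lem:apriori} only gives $|\cT_j|\le C\cE^{1/4}\cD^{1/2},$ which is too weak for a Gronwall argument. The aim of this section is to remove the terms $\cT_j.$

Throughout the section $\eps\le\delta,$ the number $\delta$ is small, and $\gamma$ is an $\eps$-flow which follows $\Gamma$ on some time interval, with $\cE\le\delta.$ We write $o(1)$ for quantities tending to $0$ with $\delta,$ uniformly in $\eps,$ $\gamma$ and $t.$ Set
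$$
\Lambda:=|\log\delta|,\qquad r:=\sqrt{\delta\Lambda},\qquad \omega:=r^2+r\sqrt{\cD}.
$$
By \eqref{eq:SW},
\begin{equation}\label{eq:short}
\int_A(1+|W|+|S|)\,ds=O(\omega)\qquad\text{whenever }|A|=O(r^2).
\end{equation}
We call a time \emph{slow} if $\cD\le\sqrt\delta\,\Lambda^{1/4}.$ At slow times $\cD+\omega+\sqrt\delta=o(r).$

\subsection{The stress at slow times}

\begin{lemma}\label{lem:stress}
At each slow time there is a set $Z\supset Y$ with $|Z|\le Cr^2,$ outside which $|\sigma-P(\theta)|\le C\omega.$
\end{lemma}

\begin{proof}
Let $\mu(s)^2:=\eps\int_{s-\eps}^{s+\eps}\kappa^2.$ On $(s-\eps,s+\eps)$ the oscillation of $\theta$ is $O(\mu(s)),$ and that of $\sigma$ is $O(\omega)$ by \eqref{eq:balance} and \eqref{eq:short}. Averaging the second expression in \eqref{eq:sigma} against a mollifier of width $\eps$ yields
\begin{equation}\label{eq:average}
|\sigma-P(\theta)|\le C(\mu+\mu^2+\omega)\qquad\text{on }\gamma.
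\end{equation}
Let $c_2^2:=\frac12\min_\Sigma g$ and $\ell:=2\eps\Lambda/c_2=O(r^2),$ and let $c_1>0$ be a small constant. Define $Z$ as the union of $Y$ and of the points $s_0$ with $\int_{s_0-2\ell}^{s_0+2\ell}\fe>c_1\eps.$ By Fubini's theorem, $|Z|\le C\delta+4\ell\delta/(c_1\eps)\le Cr^2.$

Let $s_0\notin Z$ and $s\in I:=[s_0-\ell,s_0+\ell].$ Then $\mu(s)^2\le2c_1,$ and $\fe\le c_1$ at some point within distance $\eps$ of $s.$ By Lemma \ref{lem:coercive}, $\theta(s)$ is within distance $C\sqrt{c_1}$ of $\Sigma.$ By \eqref{eq:average},
$$
\frac{\eps^2}2\kappa^2=(P(\theta)-\sigma)\cdot\tau\le C(\sqrt{c_1}+\omega)\qquad\text{on }I.
$$
Hence, for small $c_1$ and $\delta,$ we have $\eps|\kappa|\le1$ and $q:=g(\theta)-\eps^2\kappa^2/2\ge c_2^2$ on $I.$ Now \eqref{eq:S} reads $-\eps^2\kappa_{ss}+q\kappa=S,$ and the maximum principle on $I$ gives
$$
\eps|\kappa(s)|\le2e^{-c_2(\ell-|s-s_0|)/\eps}+\frac1{2c_2}\int_Ie^{-c_2|s-s'|/\eps}|S(s')|\,ds'.
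$$
For $|s-s_0|\le\ell/2$ the right-hand side is at most $2\delta+C\omega.$ Thus $\mu(s_0)\le C\omega,$ and \eqref{eq:average} concludes the proof.
\end{proof}

\subsection{Wrinkles}
We now consider one convex vertex, label it $j=0$ and drop the index from $\theta_j^\pm,$ $H_j^\pm,$ $u_j$ and so on. At a slow time, the set $\{|a|<a_0\}\setminus Z$ is the disjoint union of the two \emph{phases}
$$
\Omega^\pm:=\{|a|<a_0,\ |\theta-\theta^\pm|<2\eta\}\setminus Z,
$$
and $M_0\setminus Z=(\Omega^-\cap\{a\ge0\})\cup(\Omega^+\cap\{a<0\}).$

For $2r\le R\le a_0/4,$ let $I_R$ be the smallest interval of parameters containing all points where the lifting of $a$ lies in $[-R,R].$ By Lemma \ref{lem:apriori}, this arc has length $O(R),$ it lies within distance $O(R)$ of the vertex, and $|a|\le2R$ on it. Since $|M\cup Z|=o(r),$ we can fix points
$$
s^\pm\in\Omega^\pm\qquad\text{with}\qquad r\le\pm a(s^\pm)\le2r.
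$$
The next lemma shows that a piece of one phase enclosed by the other phase forces a proportional amount of dissipation.

\begin{lemma}[Dissipation of wrinkles]\label{lem:wrinkles}
There is a constant $R_0\in(0,a_0/8]$ such that the following hold at slow times, for $2r\le R\le a_0/4.$
\begin{itemize}
\item[(a)] $|\theta-\theta^\pm|\le CR$ on $\Omega^\pm\cap I_R.$
\item[(b)] If $s_1<s_2$ belong to $\Omega^\mp\cap I_R,$ then
$$
(H^\pm)^2\,|\Omega^\pm\cap(s_1,s_2)|\le(b^\pm)^2\int_{\Omega^\pm\cap I_R}W^2ds+C(R^2+\omega).
$$
\item[(c)] $\Omega^\mp\cap\{r\le\pm a\le R_0\}=\emptyset,$ and $|M_0\cap\{|a|\ge r\}|\le Cr^2.$
\end{itemize}
\end{lemma}

\begin{proof}
We treat the upper signs. As $\cD\le R,$
\begin{equation}\label{eq:L1}
\int_{I_R}(1+|W|+|S|)\,ds\le CR.
\end{equation}

(a) By \eqref{eq:balance} and \eqref{eq:L1}, the oscillation of $\sigma$ on $I_R$ is $O(R).$ Lemma \ref{lem:stress} then gives $|P(\theta(s))-P(\theta(s^-))|\le CR$ for $s\in\Omega^+\cap I_R,$ and we apply \eqref{eq:transversal}.

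(b) Since $P'(\theta^-)\cdot\tau^-=0,$ assertion (a) and Lemma \ref{lem:stress} show that $\sigma\cdot\tau^-=f(\theta^-)+O(R^2+\omega)$ at both $s_1$ and $s_2.$ Hence
$$
\int_{s_1}^{s_2}S\,\nu\cdot\tau^-\,ds=O(R^2+\omega).
$$
On $I_R,$ the factor $\nu\cdot\tau^-$ is $O(R)$ in $\Omega^-$ and $\nu^+\cdot\tau^-+O(R)$ in $\Omega^+,$ where $\nu^+\cdot\tau^-\ne0.$ Setting $A:=\Omega^+\cap(s_1,s_2)$ and using \eqref{eq:short} and \eqref{eq:L1}, we deduce $\int_AS\,ds=O(R^2+\omega).$ On the other hand, \eqref{eq:SW} and \eqref{eq:onGamma} give $S=b^+W+H^++O(R)(1+|W|)$ on $A.$ Therefore
$$
H^+|A|\le b^+\int_A|W|\,ds+C(R^2+\omega)
\le\frac{H^+}2|A|+\frac{(b^+)^2}{2H^+}\int_AW^2ds+C(R^2+\omega),
$$
which is (b).

(c) Suppose that $s_2\in\Omega^-$ and $a(s_2)=R/2\in[r,R_0].$ The part of $(s^-,s_2)$ where $a\ge0$ has length at least $cR,$ and it lies in $\Omega^+$ up to a set of length $o(r).$ Thus (b) gives $cR\le o(r)+CR^2.$ This is impossible if $R_0,$ and then $\delta,$ are small enough. The last assertion follows, because $|Z|\le Cr^2$ and $|M_0\cap\{|a|\ge R_0\}|\le C\delta.$
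\end{proof}

\subsection{Averaged heights and the shifted corner}
Fix $\phi\in C_c^\infty(1,2)$ with $\phi\ge0$ and $\int\phi=1,$ and let $\phi_R(a):=R^{-1}\phi(a/R).$ Writing $da=a_s\,ds,$ we define, at all times and for $r\le R\le R_0,$
$$
z^\pm(R,t):=\int_\gamma\phi_R(\pm a)\,w\,da,\qquad
\zeta:=\frac{z^--z^+}2,\qquad y:=\frac{z^-+z^+}2.
$$
Thus $z^\pm$ are averaged heights of $\gamma$ over the two arcs. In the affine coordinates $(a,n),$ the point $(\zeta,y)$ is the intersection of the lines $n=\pm a+z^\pm.$ We denote its value for $R=r$ by $(\zeta_r,y_r).$

Let $J(t):=1/\det(u,v)$ be the Jacobian of $x\mapsto(a,w)$ near the vertex. The time derivatives of $a$ and $w$ along the flow are $\dot a=\nabla a\cdot(V\nu-B)$ and $\dot w=\nabla w\cdot(V\nu-B),$ so that $a_s\dot w-w_s\dot a=JW.$ After an integration by parts we get, for any $C^1$ function $\psi(a,t)$ supported in $|a|<a_0,$
\begin{equation}\label{eq:flux}
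\frac d{dt}\int_\gamma\psi\,w\,da=J\int_\gamma\psi\,W\,ds+\int_\gamma\psi_t\,w\,da.
\end{equation}
In particular, $z^\pm$ and their derivatives in $R$ are $C^1$ in time.

\begin{lemma}[Estimates for the heights]\label{lem:heights}
Each $z\in\{z^+,z^-,\zeta,y\}$ satisfies
\begin{gather}
|z|\le C\|w\|_\infty\le C\sqrt\delta,\qquad |z_t|\le C\sqrt{\cD/R},\qquad \int_r^{R_0}z_t^2\,dR\le C\cD,\label{eq:zt}\\
\int_r^{R_1}|z_R|\,dR\le C\big(\sqrt{R_1\delta}+\delta/r\big)\qquad\text{for }r\le R_1\le R_0.\label{eq:zR}
\end{gather}
Moreover, $\|z_R\|_{L^2(r,R_0)}$ is $O(\delta^{1/4})$ at all times and $O(r)$ at slow times.
\end{lemma}

\begin{proof}
The set $N_R:=\{R\le|a|\le2R\}$ has length $O(R),$ which gives the bound for $|z|.$ By the Cauchy--Schwarz inequality and Fubini's theorem it also gives
\begin{equation}\label{eq:hardy}
\int_r^{R_0}\Big(\frac1R\int_{N_R}|\varphi|\,ds\Big)^2dR\le C\int_\gamma\varphi^2ds\qquad\text{for all }\varphi\in L^2(\gamma).
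\end{equation}
By \eqref{eq:flux}, $|z_t|\le CR^{-1}\int_{N_R}|W|\,ds,$ and \eqref{eq:zt} follows.

Next, $\partial_R[\phi_R(\pm a)]=-\partial_a[\frac aR\phi_R(\pm a)].$ Integrating by parts and using Lemma \ref{lem:apriori} (c), we find
$$
|z_R|\le\frac CR\int_{N_R}\sqrt{\fe}\,ds+\frac CR|M_0\cap N_R|.
$$
By \eqref{eq:hardy}, the first summand has norm $O(\sqrt\delta)$ in $L^2(r,R_0).$ With $m_0:=|M_0\cap\{|a|\ge r\}|,$ the second has norm $O(m_0)$ in $L^1$ and $O(m_0/\sqrt r)$ in $L^2.$ Finally, $m_0\le C\delta/r$ at all times, and $m_0\le Cr^2$ at slow times.
\end{proof}

Note that $\zeta_r=o(r).$ At slow times, the parts of the phases lying on the wrong side of the shifted corner are
$$
A^+:=\Omega^+\cap\{-r<a<\zeta_r\},\qquad A^-:=\Omega^-\cap\{\zeta_r\le a<r\}.
$$
Since $H_j^+H_j^->0,$ there is a constant $\vartheta\in(0,1)$ such that
\begin{equation}\label{eq:vartheta}
(H_j^+-H_j^-)^2\le\vartheta^2\big((H_j^+)^2-H_j^+H_j^-+(H_j^-)^2\big)\qquad\text{for all }j\text{ and }t.
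\end{equation}

\begin{lemma}[Shifted corner]\label{lem:shift}
At slow times,
\begin{equation}\label{eq:absorb}
|H^+-H^-|\int_{A^+\cup A^-}|W|\,ds\le\vartheta\int_{I_{2r}}b(\theta)W^2ds+o(1)\cD+C\sqrt{\omega\cD},
\end{equation}
and
\begin{equation}\label{eq:tip}
w+|\zeta_r|-y_r=O(\cD+r^2)\qquad\text{on }\{|a-\zeta_r|\le\delta\}.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: the lengths of $A^+$ and $A^-$ are proportional.} On $I_{2r}$ we have $w=n-|a|+O(r^2).$ By Lemma \ref{lem:wrinkles} (a) and the definition of $u$ and $v,$
$$
(a_s,n_s)=\frac{(1,\pm1)}{\lambda^\pm}+O(r)\qquad\text{on }\Omega^\pm\cap I_{2r}.
$$
Let $s_0$ and $s$ be points with $|a(s_0)-\zeta_r|\le\delta$ and $r\le a(s)\le2r.$ By Lemmas \ref{lem:apriori} (a) and \ref{lem:wrinkles} (c), the sets $\Omega^-\cap(s_0,s)$ and $A^-$ coincide up to length $O(\delta).$ Integrating $(n-a)_s$ from $s_0$ to $s,$ we find
$$
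w(s)=n(s_0)-\zeta_r-2|A^-|/\lambda^-+O(r^2).
$$
The measure $\phi_r(a)\,da$ has mass one and bounded total variation, so the same formula holds for $z^+(r,t).$ Integrating $(n+a)_s$ on the other side, we get likewise
$$
z^-(r,t)=n(s_0)+\zeta_r-2|A^+|/\lambda^++O(r^2).
$$
Set $m:=|A^+|/\lambda^+.$ The difference and the sum of the two formulas yield
\begin{equation}\label{eq:proportional}
|A^\pm|=\lambda^\pm m+O(r^2),\qquad n(s_0)=y_r+2m+O(r^2).
\end{equation}

{\it Step 2: estimate of $m.$} Let $\cD^\pm:=b^\pm\int_{\Omega^\pm\cap I_{2r}}W^2ds.$ We claim that
\begin{equation}\label{eq:cubic}
(H^\pm)^3m\le\cD^\pm+C\omega.
\end{equation}
If one of the sets $A^\pm$ is empty, then $m=O(r^2)$ and there is nothing to prove. Otherwise pick $s_2\in A^-.$ Up to length $O(\delta),$ the set $A^+$ lies in $(s^-,s_2).$ Lemma \ref{lem:wrinkles} (b) with $R=2r$ gives $(H^+)^2|A^+|\le b^+\cD^++C\omega.$ Since $\lambda^+=b^+H^+$ by \eqref{eq:lambda}, this is \eqref{eq:cubic} with the upper sign. The other sign is symmetric.

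{\it Step 3: conclusion.} By \eqref{eq:cubic}, $m=O(\cD+r^2),$ and \eqref{eq:tip} follows from \eqref{eq:proportional}. Moreover, adding the two inequalities \eqref{eq:cubic}, we get
$$
\frac{|A^+|}{b^+}+\frac{|A^-|}{b^-}=(H^++H^-)m+O(r^2)\le\frac{\cD^++\cD^-}{(H^+)^2-H^+H^-+(H^-)^2}+C\omega.
$$
By the Cauchy--Schwarz inequality and \eqref{eq:vartheta}, the left-hand side of \eqref{eq:absorb} is at most $\vartheta(\cD^++\cD^-)+C\sqrt{\omega\cD}.$ It remains to recall that $b^\pm=b(\theta)+O(r)$ on $\Omega^\pm\cap I_{2r}.$
\end{proof}

\subsection{The corrector}
Let $\Theta$ be a smooth function with $\Theta=0$ on $(-\infty,-\delta],$ $\Theta=1$ on $[\delta,+\infty)$ and $0\le\Theta'\le C/\delta.$ Put $\psi(a,t):=\Theta(a)-\Theta(a-\zeta_r(t))$ and
$$
Q:=\int_\gamma\psi\,w\,da+\frac12\zeta_r|\zeta_r|+\int_r^{R_0}y\,\zeta_R\,dR.
$$
Let $\mathcal Q$ be the sum of $(H^+-H^-)J^{-1}Q$ over all vertices, the concave ones being treated after reflection. Let $\bar z(t)$ be the supremum of $|z^\pm(R,t)|$ over $R\in[r,R_0],$ both signs and all vertices.

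\begin{proposition}[Corrected inequality]\label{prop:corrected}
For small $\delta$ we have
\begin{equation}\label{eq:Qsize}
|\mathcal Q|\le C\sqrt\delta\,(\bar z+\delta)\le C\delta
\end{equation}
and, for a.e. $t,$
\begin{equation}\label{eq:corrected}
(\cE-\mathcal Q)'+c\,\cD\le C\delta\Lambda.
\end{equation}
\end{proposition}

\begin{proof}
The part of $\gamma$ where $\psi\neq0$ has length $O(|\zeta_r|+\delta).$ Hence \eqref{eq:Qsize} follows from \eqref{eq:zt} and \eqref{eq:zR}.

The measure $\Theta'(a-\zeta_r)\,da$ on $\gamma$ has mass one and, by Lemma \ref{lem:apriori} (a), bounded total variation. By \eqref{eq:flux} and an integration by parts in $R,$
\begin{equation}\label{eq:Qprime}
\begin{split}
Q'-J\int_\gamma\psi W\,ds={}&\zeta_r'\int_\gamma\big(w+|\zeta_r|-y_r\big)\Theta'(a-\zeta_r)\,da\\
&+(y\zeta_t)(R_0,t)+\int_r^{R_0}(y_t\zeta_R-y_R\zeta_t)\,dR.
\end{split}
\end{equation}

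{\it Case 1: the time is slow.} Then $|\zeta_r'|\le C\sqrt{\cD/r}=o(1).$ By \eqref{eq:tip} and Lemma \ref{lem:heights}, the right-hand side of \eqref{eq:Qprime} is $o(1)\cD+O(\omega).$ Almost everywhere on $\{|a|<r\}\setminus Z$ we have
$$
1_{M_0}\operatorname{sgn}a=1_{\{a\ge0\}}-1_{\Omega^+}=\big(1_{\{a\ge0\}}-1_{\{a\ge\zeta_r\}}\big)+1_{A^-}-1_{A^+},
$$
and the bracket equals $\psi$ outside a set of length $O(\delta).$ Thus, by Lemma \ref{lem:wrinkles} (c) and \eqref{eq:short},
$$
\cT_0=(H^+-H^-)\Big(\int_\gamma\psi W\,ds+\int_{A^-}W\,ds-\int_{A^+}W\,ds\Big)+O(\omega).
$$
We now apply \eqref{eq:absorb} and sum over the vertices. The corresponding arcs $I_{2r}$ are disjoint, and differentiating the coefficients $(H^+-H^-)J^{-1}$ contributes $O(\delta).$ We obtain
\begin{equation}\label{eq:TQ}
\sum_j\cT_j-\mathcal Q'\le(\vartheta+o(1))\cD+C\big(\omega+\sqrt{\omega\cD}\big).
\end{equation}

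{\it Case 2: the time is not slow.} Both $M$ and the set where $\psi\ne0$ have length $O(\sqrt\delta).$ Together with Lemma \ref{lem:heights}, this shows that $\cT_j,$ $\int\psi W\,ds$ and all terms on the right of \eqref{eq:Qprime} are $O(\delta^{1/4}\sqrt{\cD}).$ Since $\delta^{1/4}\sqrt{\cD}\le\Lambda^{-1/8}\cD,$ inequality \eqref{eq:TQ} holds again.

By Young's inequality, $\omega+\sqrt{\omega\cD}$ is bounded by an arbitrarily small multiple of $\cD$ plus a multiple of $r^2=\delta\Lambda.$ As $\vartheta<1,$ \eqref{eq:corrected} follows from \eqref{eq:TQ} and Proposition \ref{prop:relative}.
\end{proof}

\section{Convergence to the evolution with corners}\label{sec:convergence}

We can now state and prove the main result.

\begin{theorem}[Vanishing regularization]\label{teo:main}
Let $f$ satisfy {\rm(A)} and let $\{\Gamma(t)\}_{t\in[0,T]}$ be an admissible flow. There are constants $C,\beta,\rho_0>0$ with the following property. Let $\eps>0$ and let $\gamma_0$ be a smooth immersed closed curve with
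$$
\rho:=\eps+d(\gamma_0,\Gamma(0))+|\cF_\eps(\gamma_0)-\cF_0(\Gamma(0))|\le\rho_0.
$$
Then the $\eps$-flow $\gamma$ starting from $\gamma_0$ satisfies, for all $t\in[0,T],$
\begin{itemize}
\item[(a)] $d(\gamma(t),\Gamma(t))\le C\rho^\beta;$
\item[(b)] $|\cF_\eps(\gamma(t))-\cF_0(\Gamma(t))|+\eps^2\int_{\gamma(t)}\kappa^2ds\le C\rho^\beta.$
\end{itemize}
Moreover, with $B$ the extension of the velocity of $\Gamma$ defined in Section \ref{sec:relative},
\begin{itemize}
\item[(c)] $\int_0^T\int_{\gamma(t)}(V-B\cdot\nu)^2ds\,dt\le C\rho^{2\beta}.$
\end{itemize}
In particular, if $\gamma_0^\eps\to\Gamma(0)$ and $\cF_\eps(\gamma_0^\eps)\to\cF_0(\Gamma(0))$ as $\eps\to0,$ then the corresponding $\eps$-flows converge to $\Gamma$ uniformly on $[0,T].$
\end{theorem}

Such initial curves always exist. Mollifying the arclength parametrization of $\Gamma(0)$ at scale $\eps$ gives an immersed curve with $\rho=O(\eps),$ since the tangent turns by less than $\pi$ at each vertex.

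\begin{proof}
{\it Step 1: short time intervals.} We claim that there are constants $\alpha>1$ and $\bar\delta>0$ with the following property. Let $\eps\le\delta\le\bar\delta,$ and suppose that $\gamma(t_0)$ follows $\Gamma(t_0)$ with $\cE(t_0)\le\delta/\alpha.$ Put $\Delta:=1/(\alpha\Lambda).$ Then $\gamma$ follows $\Gamma$ on $[t_0,t_0+\Delta]\cap[0,T],$ and there
\begin{equation}\label{eq:step}
\cE(t)+c\,\mathcal I(t)\le\frac\delta2,\qquad \mathcal I(t):=\int_{t_0}^t\cD\,dt'.
\end{equation}

By Lemma \ref{lem:apriori} (c), the curve cannot reach $\partial\cU(t)$ while $\cE\le\delta,$ and the degree of $a\circ\gamma$ is then preserved. So, by continuity, it suffices to prove \eqref{eq:step} assuming that $\gamma$ follows $\Gamma$ with $\cE\le\delta$ on $[t_0,t].$

Lemma \ref{lem:apriori} (c), applied with $\delta/\alpha,$ and \eqref{eq:zt} give $\bar z(t_0)\le C\sqrt{\delta/\alpha}.$ For small $\delta$ we have $r\le\sqrt\Delta\le R_0.$ If $R\ge\sqrt\Delta,$ then by \eqref{eq:zt}
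$$
|z^\pm(R,t)-z^\pm(R,t_0)|\le C\Delta^{1/4}\sqrt{\mathcal I(t)}.
$$
If $R\le\sqrt\Delta,$ then by \eqref{eq:zR}
$$
|z^\pm(R,t)-z^\pm(\sqrt\Delta,t)|\le C\big(\Delta^{1/4}+\Lambda^{-1/2}\big)\sqrt\delta.
$$
Hence \eqref{eq:Qsize} implies
$$
|\mathcal Q(t_0)|+|\mathcal Q(t)|\le C\alpha^{-1/2}\delta+o(1)\big(\delta+\mathcal I(t)\big).
$$
Integrating \eqref{eq:corrected} and using $\delta\Lambda\Delta=\delta/\alpha,$ we arrive at
$$
\cE(t)+c\,\mathcal I(t)\le C\alpha^{-1/2}\delta+o(1)\big(\delta+\mathcal I(t)\big),
$$
with $c$ and $C$ independent of $\alpha.$ Choosing first $\alpha$ large and then $\bar\delta$ small proves the claim.

{\it Step 2: the initial relative energy.} A curve $\gamma$ of length $L$ at small Fr\'echet distance from $\Gamma(t)$ follows $\Gamma(t).$ For any matching of the parametrizations,
$$
\int\xi(\gamma)\cdot d\gamma-\int\xi(X)\cdot dX=\int(\xi(\gamma)-\xi(X))\cdot d\gamma-\int(\gamma-X)\cdot d(\xi(X)).
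$$
Since $\xi$ is Lipschitz and $\int\xi(X)\cdot dX=\cF_0(\Gamma(t)),$ it follows that
\begin{equation}\label{eq:compare}
\big|\cE-\cF_\eps(\gamma)+\cF_0(\Gamma(t))\big|\le C(1+L)\,d(\gamma,\Gamma(t)).
\end{equation}
As $L\le C\cF_\eps(\gamma),$ we conclude that $\max\{\eps,\cE(0)\}\le\delta_0:=C\rho.$

{\it Step 3: iteration.} Set $\delta_k:=\alpha^k\delta_0,$ $\Lambda_k:=|\log\delta_k|,$ $t_0:=0$ and $t_{k+1}:=t_k+1/(\alpha\Lambda_{k+1}).$ As long as $\delta_{k+1}<1,$
$$
\log\Lambda_k-\log\Lambda_{k+1}\le\frac{\log\alpha}{\Lambda_{k+1}}=(t_{k+1}-t_k)\,\alpha\log\alpha.
$$
Let $2\beta:=e^{-T\alpha\log\alpha},$ and take $\rho_0$ so small that $\alpha\delta_0^{2\beta}\le\bar\delta.$ By induction, $t_k\le T$ implies $\Lambda_k\ge2\beta\Lambda_0,$ and hence $\delta_{k+1}\le\alpha\delta_0^{2\beta}\le\bar\delta.$ In particular, $t_k>T$ after finitely many steps. Applying Step 1 on each $[t_k,t_{k+1}]$ with $\delta=\delta_{k+1}$ and summing a geometric series, we get
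$$
\sup_{[0,T]}\cE+\int_0^T\cD\,dt\le C\rho^{2\beta}.
$$
This contains (c). Assertion (a) follows from Lemma \ref{lem:apriori} (c), and (b) from \eqref{eq:compare} and Lemma \ref{lem:coercive}.
\end{proof}

\section{Convex curves}\label{sec:convex}

Here $U=0.$ We check that convex admissible flows exist until the enclosed area vanishes, so that Theorem \ref{teo:main} covers their whole lifespan. The argument adapts classical estimates of Gage--Hamilton \cite{GH} and Tso \cite{Tso}; see \cite{AG89,AG94} for the general theory of convex evolutions with corners.

Let $\Gamma^0$ be a convex admissible curve, oriented counterclockwise, with $\kappa^*>0$ on each closed arc. Its tangent angle runs once through $\Sigma.$ We view $V=g\kappa^*/b$ as a function of $\theta\in\Sigma,$ and extend it continuously to the missing intervals by solving $V_{\theta\theta}+V=0.$ The extension is positive, since these intervals are shorter than $\pi.$ Consider the problem
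\begin{equation}\label{eq:convex}
V_t=\frac bg\,V^2(V_{\theta\theta}+V)\ \text{ in }\Sigma,\qquad V_{\theta\theta}+V=0\ \text{ outside }\Sigma,\qquad V(\cdot,t)\in C^1.
\end{equation}
The last two conditions express $V_\theta$ on $\partial\Sigma$ as a linear function of the values of $V$ on $\partial\Sigma.$ We call $\Gamma^0$ \emph{compatible} if the initial datum satisfies the compatibility conditions of all orders for this boundary value problem. This holds, for instance, if $V_{\theta\theta}+V=0$ in a neighbourhood of each closed missing interval.

\begin{corollary}[Convex evolution]\label{cor:convex}
Let $\Gamma^0$ be as above and compatible, let $A_0$ be the area it encloses, and set
$$
T^\dag:=A_0\Big(\int_\Sigma\frac gb\,d\theta\Big)^{-1}.
$$
Then an admissible flow starting from $\Gamma^0$ exists on $[0,T^\dag),$ and its area tends to $0$ as $t\nearrow T^\dag.$ If $\gamma_0^\eps\to\Gamma^0$ and $\cF_\eps(\gamma_0^\eps)\to\cF_0(\Gamma^0),$ then the $\eps$-flows starting from $\gamma_0^\eps$ converge to it, together with their energies, locally uniformly in $[0,T^\dag).$
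\end{corollary}

\begin{proof}
By Theorem \ref{teo:main}, only the first assertion needs a proof. Cutting each component of $\Sigma$ at its midpoint turns \eqref{eq:convex} into a diagonal parabolic system on one interval. At one end there are transmission conditions, and at the other Neumann conditions with a zero order coupling. By the Schauder theory for parabolic systems \cite{Solonnikov} there is a smooth positive local solution, which continues as long as $V$ and $1/V$ are bounded in a parabolic H\"older norm.

Let $h_0=-X\cdot\nu$ be the support function of $\Gamma^0$ and $h:=h_0-\int_0^tV\,dt'.$ By \eqref{eq:convex}, $h_{\theta\theta}+h$ equals $g/(bV)$ in $\Sigma$ and $0$ elsewhere. Hence $X:=h_\theta\tau-h\nu$ defines an admissible flow of nested convex curves, whose area decreases at the rate $\int_\Sigma g/b\,d\theta.$ Suppose that its maximal existence time is less than $T^\dag.$ Then all the curves enclose a disc of some radius $2\varrho,$ which we centre at the origin.

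The function $V$ is $C^1$ and strictly concave on the missing intervals. So its minimum is attained in the interior of $\Sigma,$ and it is nondecreasing in time by \eqref{eq:convex}. Next let $q:=V/(h-\varrho)$ and $\bar q:=\max_\theta q.$ The $C^1$ function $\varphi:=V-\bar q(h-\varrho)\le0$ satisfies $\varphi_{\theta\theta}+\varphi=\bar q\varrho>0$ on the missing intervals, and so it has no zero in their closure. Thus $\bar q$ is attained in the interior of $\Sigma.$ At such a point $V_{\theta\theta}+V\le q(g/(bV)-\varrho),$ whence
$$
q_t\le q^2\Big(2-\varrho\,\frac bg\,V\Big)\le q^2(2-c\varrho^2q).
$$
Therefore $V$ is bounded above. Finally,
$$
\frac d{dt}\int_0^{2\pi}(V_\theta^2-V^2)\,d\theta=-2\int_\Sigma\frac{g}{bV^2}V_t^2\,d\theta.
$$
So $V$ is bounded in $L^\infty_tH^1_\theta\cap H^1_tL^2_\theta,$ and hence in a H\"older norm. This contradicts maximality.
\end{proof}

\begin{example}[Shrinking Wulff shapes]
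Let $b=1/f.$ The curves $X=R(t)(f'\tau-f\nu),$ $\theta\in\Sigma,$ bound dilations of the Wulff shape, and they form an admissible flow when $R(t)=\sqrt{R(0)^2-2t}.$ Thus, if the corners are rounded at scale $\eps,$ the solution of \eqref{eq:DGP} stays within distance $C\eps^\beta$ of the self-similarly shrinking Wulff shape on any interval $[0,T]$ with $T<R(0)^2/2.$
\end{example}

\section{Final remarks}\label{sec:final}

The exponent $\beta$ in Theorem \ref{teo:main} deteriorates with $T$ because of the logarithm in Lemma \ref{lem:stress}, and we do not expect it to be optimal.

Two situations are not covered by our proof. The first is the passage through a time at which an arc disappears. The second is that of initial curves containing arcs with missing orientations, which must be approximated by fine wrinkles. On such an arc the relaxed weighted curvature vanishes, so that the strict inequality $\vartheta<1$ in \eqref{eq:vartheta} is lost at its endpoints. In view of \cite{BBMN}, we expect the following.

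\begin{conjecture}
Let $\Gamma^0$ be a Lipschitz Jordan curve. Suppose that $\gamma_0^\eps\to\Gamma^0$ and that $\cF_\eps(\gamma_0^\eps)$ converges to the length of $\Gamma^0$ measured with the convexified anisotropy. Then the $\eps$-flows converge to the relaxed evolution of \cite{GSS}, as long as the latter consists of Jordan curves.
\end{conjecture}

\end{document}
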